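# Extra-large Artin groups are residually finite, and linear if all labels are at least six

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Artin group of extra-large type is residually finite. If all labels are at least 6, the group virtually embeds in a right-angled Artin group, and so is linear over $\mathbb Z$. Neither result restricts the rank, the shape of the defining graph, or the parity of the labels.

## 1. Introduction

Let $\Gamma$ be a finite simplicial graph with vertex set $S$, edge set $E$ and labels $m_e\ge 2$. Write $\langle s,t\rangle_m$ for the word $sts\cdots$ of length $m$. The Artin group of $\Gamma$ is
$$A=\langle S\mid \langle s,t\rangle_{m_e}=\langle t,s\rangle_{m_e}\text{ for } e=\{s,t\}\in E\rangle .$$
Put $\Delta_e=\langle s,t\rangle_{m_e}$. The group has *large type* if all $m_e\geq 3$, and *extra-large type* if all $m_e\ge4$.

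### Previous results

Linearity is known for spherical Artin groups [CW, D], for right-angled Artin groups [DJ], and for a few other families, such as those defined by forests [L, PW]. Residual finiteness is also known in the following cases.

- Even Artin groups of FC type [BMP], and certain combinations of residually finite Artin groups [BJP].
- Most Artin groups of rank three, and certain groups of higher rank that split as graphs of free groups [J1, J2, J3, JS].
- Triangle-free graphs having no 4-cycle with all labels 2, by Goldman [Go].

Goldman [Go] and Mangioni–Sisto [MS] showed that Artin groups of large and hyperbolic type are residually hyperbolic. This class contains the extra-large groups. Mangioni and Sisto deduced residual finiteness *conditionally* on that of certain explicit hyperbolic quotients. They asked whether these Artin groups and their quotients are residually finite, and noted that residual finiteness was unknown even for generic Artin groups.

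As far as I know, no extra-large Artin group on a complete graph with at least four vertices was known to be residually finite, and none whose graph contains a triangle was known to be linear.

### New results

For $p\in\{5,6,7,\dots,\infty\}$ and $q\in\{2,4,6,\dots,\infty\}$ let
$$G(p,q)=A/\langle\!\langle s^p,\ \Delta_e^q : s\in S,\ e\in E\rangle\!\rangle ,$$
omitting relators with infinite exponent. Thus $A=G(\infty,\infty)$.

**Theorem A.** Every Artin group of extra-large type is residually finite. So are its Shephard quotients $G(p,\infty)$ for $p\ge5$.

**Theorem B.** If all labels are at least 6, then a finite-index subgroup of $A$ embeds in a finitely generated right-angled Artin group.

**Theorem C.** If $A$ has extra-large type and $p,q$ as above are finite, then $G(p,q)$ is hyperbolic and virtually compact special.

Theorem A answers the question of Mangioni and Sisto whenever the label 3 does not occur. It also shows that all extra-large Artin groups are Hopfian.

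By induction from a finite-index subgroup, the groups of Theorem B are linear over $\mathbb Z$ and act properly on locally finite, finite-dimensional CAT(0) cube complexes. Haettel had constructed such actions for certain triangle-free graphs [Hae]. In general they cannot be cocompact [HJP].

Theorem B covers generic Artin groups in the model of [GV]: on $n$ generators with labels uniform in $\{\infty,2,\dots,f(n)\}$, its hypothesis holds with probability tending to 1 when $f(n)/n^2\to\infty$.

We do not settle residual finiteness with labels 2 or 3, or linearity with labels below 6.

### Method

The starting point is Jankiewicz's proof of finite stature for triangle Artin groups [J3]. She computes intersections of edge groups by fibre products of graphs, and controls them by filling in monochrome cycles.

We replace her Bass–Serre tree by a CAT(0) polygonal complex, which exists in every rank. Its vertex group is the free group on the $\Delta_e$. The off-diagonal fibre products of its edge graphs are points and single monochrome cycles (Lemma 2.1). This one fact gives nonpositive curvature and, once the cycles are filled, acylindricity.

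The use of the quotients $G(p,q)$ follows [Go, MS]. For Theorem B we use two kinds of walls, modelled on the vertical and horizontal surfaces of Przytycki–Wise [PW].

### Quoted results

We use standard CAT(0) geometry from [BH], and the following results.

**(Q1)** [C+, Hag] A CAT(0) square complex is Gromov hyperbolic unless its 1-skeleton contains isometrically embedded $n\times n$ grids for all $n$.

**(Q2)** (Martin [M1]; [M2] for non-simple complexes of groups.) Let $G$ act cocompactly and without inversions on a Gromov hyperbolic, CAT(0), piecewise Euclidean simplicial complex. Suppose that each simplex stabilizer is hyperbolic, and quasiconvex in the stabilizers of its faces. Suppose that the fixed sets of infinite subgroups have uniformly bounded diameter. Then $G$ is hyperbolic and the simplex stabilizers are quasiconvex in $G$.

**(Q3)** (Groves–Manning [GM, Theorem D], building on Agol and Wise.) A hyperbolic group acting cocompactly on a CAT(0) cube complex, with quasiconvex and virtually compact special cell stabilizers, is virtually compact special.

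**(Q4)** [HW, Mi] In a hyperbolic, virtually compact special group, every finite product of quasiconvex subgroups is closed in the profinite topology. In particular the group is residually finite.

## 2. A polygonal complex

From now on all $m_e\ge4$. Fix $p,q$ as above and let $G=G(p,q)$.

Let $\sigma_e$ be the permutation of the two endpoints of $e$ that is trivial for even $m_e$ and nontrivial for odd $m_e$. Then $s\Delta_e=\Delta_e\sigma_e(s)$ for $s\in e$.

### Ribbons

Let $F$ be the free product of the cyclic groups $\langle d_e\mid d_e^q\rangle$, $e\in E$. Let $T$ be the tree whose vertices are the *elements* $h\in F$ and the *cosets* $h\langle d_e\rangle$, with adjacency given by membership. The *star* of a coset is the subtree spanned by it and its elements.

A *ribbon* is a class $[h,s]$ of the equivalence relation on $F\times S$ generated by
$$(h,s)\sim(hd_e,\sigma_e(s))\qquad(s\in e).\tag{1}$$
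For a ribbon $x$, let $T_x\subset T$ be the subtree spanned by the elements $h$ and the cosets $h\langle d_e\rangle$ with $(h,s)\in x$ and $s\in e$. It contains the star of each of its cosets.

**Lemma 2.1.**

(a) Each ribbon projects injectively to $F$. For $e=\{s,t\}$, the coset $h\langle d_e\rangle$ lies in $T_x$ exactly for $x=[h,s]$ and $x=[h,t]$.

(b) Let $s\neq t$. Then $T_{[h,s]}\cap T_{[h,t]}$ is the star of $h\langle d_e\rangle$ if $e=\{s,t\}\in E$, and is $\{h\}$ otherwise.

*Proof.* Since $q$ is even or infinite, $\sigma_e^j$ depends only on $d_e^j$. So consecutive moves (1) with the same $e$ can be merged. It follows that $(h,s)\sim(h',s')$ exactly when the normal form $h^{-1}h'=d_{e_1}^{j_1}\cdots d_{e_n}^{j_n}$ admits letters $s=s_0,\dots,s_n=s'$ with
$$s_{i-1}\in e_i,\qquad s_i=\sigma_{e_i}^{j_i}(s_{i-1}).\tag{2}$$
This proves (a).

In (b), a coset adjacent to $h$ lies in both trees only if its type is $\{s,t\}$. At every element of that coset the two ribbons again carry the letters $s,t$, in some order. So the intersection, which is connected, extends no further. ∎

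Call $(s,t)$ *admissible* if $s=t$ or $\{s,t\}\in E$. Let $L$ be the simple bipartite graph with two vertices $x^+,x^-$ for each ribbon $x$, in which $[h,s]^+$ is joined to $[h,t]^-$ for all $h$ and all admissible $(s,t)$. Its girth is at least 4.

If $F$ is a subgroup of another group, we transport these notions by left translation to each coset $v=gF$. We write $T_v$ for the translate of $T$.

### The complex

**Proposition 2.2.** The map $d_e\mapsto\Delta_e$ embeds $F$ in $G$. The group $G$ acts cocompactly on a simply connected polygonal complex $X=X(p,q)$ with the following description.

1. The vertices are the cosets $gF$.
2. The oriented edges are the ribbons $[g,s]$, running from $gF$ to $gsF$.
3. The faces are the $f(g,s,t)$ with $(s,t)$ admissible, where $f(g,s,t)$ has boundary $[g,s],[gs,t],[gst,s],\dots$. For $s\ne t$ this is an $m_{\{s,t\}}$-gon, called a *braid face*. For $s=t$ it is a $p$-gon, called a *power face*.
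4. Each vertex link is a copy of $L$. Here $[g,s]^+$ represents the outgoing edge $[g,s]$, and $[g,t]^-$ represents the incoming edge $[gt^{-1},t]$. The link edge joining them is a corner of $f(g,s,t)$.

Triangulate each face as the cone on its boundary, which is a line for a power face with $p=\infty$. If each triangle is right isosceles, with its right angle at the apex, then $X$ is CAT(0).

*Proof. Step 1: a tree.* Let
$$B=\langle F,S\mid sd_e=d_e\sigma_e(s)\text{ for } s\in e\rangle .$$
Let $P$ be the presentation complex of $F$. Extending each $\sigma_e$ by the identity gives an action of $F$ on $S$, hence a cover of $P$ with vertex set $S$. At each vertex $s$, delete the loops $d_e$ with $s\notin e$, together with their 2-cells. The result $P'$ is a retract of the cover, so $P'\to P$ is $\pi_1$-injective on each component. (Lemma 2.1(b) computes the fibre product of $P'$ with itself.)

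Attach both ends of $P'\times[0,1]$ to $P$ by this map. This gives a graph of spaces with fundamental group $B$. Thus $F\le B$, and the Bass–Serre tree $Y$ is described by items 1 and 2 with $B$ in place of $G$. Its edge stabilizers are finitely generated. Since $t^{-1}d_e=d_e\sigma_e(t)^{-1}$, the rule $[g,t]\mapsto[gt^{-1},t]$ is a bijection from the ribbons at a vertex to the incoming edges.

*Step 2: lines.* For admissible $(s,t)$, the path $\dots,gt^{-1},g,gs,gst,\dots$ projects to a directed path $\ell(g,s,t)$ in $Y$. Being directed, it is a geodesic line. It is unchanged by the two operations
$$(g,s,t)\mapsto(gs,t,s),\qquad (g,s,t)\mapsto(gd_e,\sigma_e(s),\sigma_e(t))\quad(s,t\in e).\tag{3}$$
By Lemma 2.1, if two such lines share two consecutive edges, their triples are related by these operations and their inverses. In particular the lines are equal.

Attach one cone along each line. The resulting complex $\dot Y$ is simply connected, and its link at each vertex of $Y$ is $L$.

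Define
$$r(g,s,t)=g\langle s,t\rangle_{m_e}d_e^{-1}g^{-1}\quad\text{for }e=\{s,t\},\qquad r(g,s,s)=gs^pg^{-1},$$
with $r(g,s,s)=1$ if $p=\infty$. This element is invariant under (3). For the second operation, use $d_e\sigma_e(s)d_e^{-1}=s$. For the first, note that the last letter of $\langle s,t\rangle_{m_e+1}$ is $\sigma_e(s)$, so
$$s\langle t,s\rangle_{m_e}d_e^{-1}s^{-1}=\langle s,t\rangle_{m_e+1}\,\sigma_e(s)^{-1}d_e^{-1}=\langle s,t\rangle_{m_e}d_e^{-1}.$$
We therefore obtain elements $r_\ell$ with $r_{g\ell}=gr_\ell g^{-1}$. In particular $r_\ell$ is central in $\operatorname{Stab}(\ell)$.

For $s\neq t$, applying the first operation $m_e$ times and the inverse of the second once gives $(r_\ell g,s,t)$. So $r_\ell$ translates $\ell$ by $m_e$. For $s=t$ and $p<\infty$ it translates $\ell$ by $p$. If $K$ is the subgroup generated by all the $r_\ell$, then $B/K=G$.

*Step 3: filling.* This is the usual cone-off construction of geometric small cancellation theory. In the complex of groups of the action of $B$ on $\dot Y$, replace each apex group $\operatorname{Stab}(\ell)$ by $\operatorname{Stab}(\ell)/\langle r_\ell\rangle$. The other local groups mapping to it fix points of $\ell$, so they still inject. We get a complex of groups with fundamental group $B/K$.

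Its local developments are those of $\dot Y$, except at apices, where the links become cycles with $m_e$ or $p$ edges. In the stated metric, every corner of a face and every edge of an apex link has length $\pi/2$. All girths are at least 4, so the complex of groups is nonpositively curved.

By [BH, III.$\mathcal C$.4.17] it is developable, and its development $X=K\backslash\dot Y$ is CAT(0). The assertions follow. ∎

Joining each apex to the midpoints of the sides of its face makes $X$ a CAT(0) square complex.

Each edge of $X$ lies in exactly one power face. The braid face $f(g,s,t)$ has an associated *coset* at the vertex $gF$, namely $g\langle d_{\{s,t\}}\rangle$. By Lemma 2.1(b) this is well defined. The braid faces containing an edge $x$ correspond bijectively to the cosets in $T_x$.

## 3. Proof of Theorem C

Let $p,q$ be finite.

**Lemma 3.1.** $X$ is Gromov hyperbolic.

*Proof.* Suppose not. By (Q1), the square complex contains arbitrarily large grids. An apex in the interior of a grid has a 4-cycle as its link. Since $p\geq5$, it is the apex of a four-sided braid face. So $X$ contains a $3\times3$ array of such faces. Let $f$ be the central one, of type $e=\{s,t\}$.

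For each side $x$ of $f$, consider the geodesic in $T_x$ from the coset of $f$ to the coset of the neighbouring face across $x$. Let $g_x$ be its first element, with $(g_x,s_x)\in x$. The map $g\mapsto gu$, for $(g,u)\in x$, identifies $T_x$ with the corresponding tree at the head of $x$, and respects the cosets of faces. So $g_xs_x$ has the same description at the head of $x$.

Now take a vertex $v$ of $f$, and let $c$ be the coset of $f$ at $v$. The four faces of the array at $v$ give an embedded cycle $x^+,y_1^-,x_1^+,y^-$ in the link, where $y^-x^+$ is the corner of $f$. None of the four corners belongs to a power face, so $x_1,y_1\notin\{x,y\}$.

By Lemma 2.1(a), the connected set $T_{x_1}\cup T_{y_1}$ misses $c$. It contains the cosets of both neighbours of $f$ at $v$. So the geodesics from $c$ to these two cosets have the same first element.

Hence the four steps $g_x\to g_xs_x$ fit together into a closed path in $G$, whose letters alternate between $s$ and $t$. This gives $\Delta_e=stst=1$, contradicting $F\le G$. ∎

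**Lemma 3.2.** The fixed set of an infinite subgroup $H\leq G$ is empty, a point, or a single power face.

*Proof.* Let $x\neq y$ be ribbons at a vertex $v$. By Lemma 2.1, either $T_x\cap T_y$ is finite and contains an element, or the trees are disjoint and joined by a unique bridge. The stabilizer of $v$ acts freely on the elements of $T_v$. So the common stabilizer of $x$ and $y$ is finite.

Thus $H$ fixes no braid face pointwise, and does not fix two power faces that share a vertex. Because $G$ preserves the orientations of edges, the fixed set is a subcomplex of the triangulation. If it contains an edge of $X$, it contains the power face on that edge. If it contains an edge from an apex, it contains that whole face. The fixed set is convex, so the lemma follows. ∎

Vertex and edge stabilizers of $X$ are finitely generated subgroups of conjugates of the virtually free group $F$. The stabilizer of a braid face is finite. That of a power face contains an edge stabilizer with finite index.

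So all simplex stabilizers are finitely generated and virtually free, and the inclusions between them are quasiconvex. By (Q2), $G$ is hyperbolic and these stabilizers, including $F$, are quasiconvex. Applying (Q3) to the square complex proves Theorem C. ∎

## 4. Proof of Theorem A

Let $5\le p\le\infty$ and $1\neq g\in G(p,\infty)$. Put $p'=p$ if $p$ is finite, and take $p'$ large and finite otherwise. By Theorem C and (Q4), it suffices to show that $g$ survives in $G(p',q)$ for large even $q$. This is clear if $g\in F$, so assume $g\notin F$.

Write $F_q$ and $L_q$ to show the dependence on $q$.

**Claim.** Given two points of $L_\infty$, the map $L_\infty\to L_q$ does not decrease their distance when $q$ is large.

For a set $\Omega$ of elements, let $L(\Omega)$ be the union of the edges $[h,s]^+[h,t]^-$ with $h\in\Omega$. Choose a finite $\Omega\subset F_\infty$, closed under initial segments of normal forms, such that $L(\Omega)$ contains both points. Let $\bar\Omega$ be its image in $F_q$. By (2), $L(\Omega)$ maps isomorphically onto $L(\bar\Omega)$ for large even $q$. So it suffices to find a graph retraction $L_q\to L(\bar\Omega)$.

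The set $\bar\Omega$ and its adjacent cosets span a subtree of $T$. Each component $C$ of the complement is attached to this subtree at a coset $c$. If $T_x$ misses $\bar\Omega$, it lies in one such $C$, and we send $x$ to one of the two ribbons through $c$. We fix all other ribbons, and we preserve signs.

For $h\in C$, every ribbon through $h$ is then sent to one of the two ribbons through $c$. These two ribbons span a complete bipartite graph $K_{2,2}$ in $L(\bar\Omega)$. So edges go to edges, which proves the claim.

The geodesic from $F$ to $gF$ in $X(p,\infty)$ is a finite union of segments in triangles. Consider its image in $X(p',q)$. At each breakpoint the angle is still at least $\pi$ for suitable large parameters:

- At a vertex this is the claim.
- At an interior point of an edge, the two faces involved stay distinct, again by the claim.
- At an apex, the link either maps isomorphically or is a line wrapped onto a long cycle.

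So the image is a local geodesic, hence a geodesic. Its endpoints are distinct, and $g$ survives. ∎

## 5. Walls

For the rest of the paper **all labels are at least 6**. We may assume that $\Gamma$ has no isolated vertex. Indeed, joining an isolated vertex to a new vertex by an edge labelled 6 gives an Artin group that retracts onto $A$.

In this section $X$ is $X(\infty,\infty)$ or $X(6,2)$. We now make all triangles equilateral. Corners of faces then have angle $2\pi/3$, and the link condition shows that $X$ is still CAT(0).

### Tight subcomplexes

Let $Z$ be a connected polygonal complex. Let $Z\to X$ be a map that sends cells isomorphically to cells and is injective on vertex links.

A *missing corner* at a vertex $z$ is an edge of the link in $X$ that is not in $\operatorname{Lk}_Z(z)$, although both its ends are. Call $z$ *full* if it has no missing corner. Call $Z$ *tight* if, for each missing corner, the far endpoints of its two edges are full.

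**Lemma 5.1.** A tight complex embeds in $X$, and is convex if all its vertices are full. If $p<\infty$, its 1-skeleton is quasi-isometrically embedded. The intersection of two tight subcomplexes is connected or empty.

*Proof.* For each missing corner, with edges $zz'$ and $zz''$, attach to $Z$ the geodesic triangle $z'zz''$ of the corresponding face. This *ear* has angle $2\pi/3$ at $z$ and angles $\pi/6$ at $z',z''$. Call the result $Z^+$.

At a vertex that was not full, the link of $Z^+$ is a full subgraph of $L$. At a full vertex, it is a full subgraph together with some segments of length $\pi/6$. Each such segment lies on its own edge of $L$, whose other end is outside the subgraph.

In both cases, an embedded path that leaves the link of $Z^+$ and returns has length at least $2(2\pi/3-\pi/6)=\pi$. At points other than vertices, local convexity is clear. Hence $Z^+\to X$ is a local isometric embedding, and so an isometric embedding [BH, II.4.14]. This proves the first two sentences.

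In particular every face $f$ is convex, so $Z^+\cap f$ is connected or empty. If $f\not\subset Z$, it follows that $Z\cap f$ is empty or an arc. By tightness this arc has at most two edges. Since $f$ has at least six sides, $Z_1\cap Z_2\cap f$ is connected or empty for any tight $Z_1,Z_2$.

The geodesic between two vertices of $Z_1\cap Z_2$ lies in $Z_1^+\cap Z_2^+$. Its points on the 1-skeleton of $X$ therefore lie in $Z_1\cap Z_2$. Each of its segments across a face $f$ can be replaced by a path in $Z_1\cap Z_2\cap f$. ∎

### Blocks and labels

For $e\in E$, let $X_e$ be the complex of Proposition 2.2 for the graph consisting of $e$ alone. The natural map $X_e\to X$ sends each link onto the $K_{2,2}$ spanned by the two ribbons through a coset. So $X_e$ is tight, with all vertices full.

The translates $gX_e$ are called *blocks*. The blocks containing a vertex $v$ correspond to the cosets in $T_v$. Each braid face lies in exactly one block. A block containing an edge contains the power face on that edge and exactly one braid face on it.

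Both groups under consideration map onto the Coxeter group $W$ of $\Gamma$. *Label* the edge $[g,s]$ by the image of $gsg^{-1}$ in $W$. All edges of a power face have the same label. The labels in $gX_e$ are the $m_e$ reflections of a dihedral subgroup of $W$, and each of them occurs exactly once on each braid face of $gX_e$.

For a vertex $v$ of a block $D$, let $\operatorname{Near}(D,v)$ be the set of labels of the power faces of $D$ that contain $v$ or a neighbour of $v$ in $D$. For $D=gX_{\{s,t\}}$ and $v=gF$,
$$\operatorname{Near}(D,v)=g\{tst,\ t,\ s,\ sts\}g^{-1}\subset W.$$
At the neighbours $gs^{\pm1}F$ this becomes $g\{t,s,sts,ststs\}g^{-1}$, and symmetrically at $gt^{\pm1}F$. So
$$|\operatorname{Near}(D,v)\cup \operatorname{Near}(D,w)|\le5\quad\text{if $v,w$ are equal or adjacent in $D$.}\tag{4}$$

### Horizontal walls

Consider the equivalence relation on power faces generated by having the same label and lying in a common block. A *horizontal wall* $U$ is a class of this relation. It *crosses* the blocks that contain one of its members. The block $gX_e$ is crossed by $m_e$ horizontal walls, one for each label.

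The *carrier* $N(U)$ is the disjoint union of the blocks crossed by $U$, with the copies of each member of $U$ identified.

We check that $N(U)$ is tight. In $gX_{\{s,t\}}$, the two power faces at $gF$ have labels $g\{s,t\}g^{-1}$, and those at $gt^{\pm1}F$ have labels $g\{t,tst\}g^{-1}$. So the members of $U$ in a block are disjoint, and any other edge of the block has at most one endpoint on a member.

Vertices not on a member are full. At a vertex on a member, with corner $x^+x^-$, the link consists of one $K_{2,2}$ for each coset in $T_x$, glued along $x^+x^-$. It injects into $L$ by Lemma 2.1(b). Its missing corners involve neither $x^+$ nor $x^-$, so the far endpoints of their edges are full. Thus $N(U)$ is tight.

### Vertical walls

A *port* is an edge with a chosen endpoint. Whenever $x_0,x_1,x_2,x_3$ are consecutive edges of a braid face, *pair* the ports $(x_0,\text{head})$ and $(x_3,\text{tail})$. A *vertical wall* $V$ is a component of the graph whose vertices are the ports and whose edges are the pairs.

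To form the carrier $N(V)$, take one copy of the underlying edge for each port of $V$, and attach one copy of the face for each pair. The copies of edges are called *rungs*, and their chosen endpoints are *positive*.

At an end of a rung, the link consists of all braid corners at one vertex of $L$. At any other vertex it is a single corner. Since $L$ is simple and bipartite, all vertices are full. So $N(V)$ is an embedded convex subcomplex. It deformation retracts onto a copy of $V$, so $V$ is a tree.

Removing the open rungs from the 1-skeleton of $N(V)$ leaves two subdivided copies of $V$, the *positive* and *negative sides*. A face of type $e$ contributes $2$ edges to the positive side and $m_e-4\geq 2$ edges to the negative side.

### Properties of walls

A wall $U$ of either kind *passes through* a group element $g$ if $N(U)$ contains a braid face $f(g,s,t)$. The descriptions above give three facts.

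**(W1)** Only finitely many walls pass through a given element, and every wall passes through some element.

**(W2)** For a vertex $v$ of $N(U)$, the elements of $v$ through which $U$ passes are the elements of a subtree $T(U,v)\subset T_v$. This subtree is a ribbon tree $T_x$ or the star of a coset.

**(W3)** Every edge of $N(U)$ has the form $[g,s]$ for some braid face $f(g,s,t)\subset N(U)$. The wall then passes through both $g$ and $gs$.

Call two walls *apart* if their carriers share no braid face.

**Lemma 5.2.** Let $V$ be a vertical wall.

(a) Let $Z$ be tight with all vertices full. Suppose a rung $x$ of $V$ is not in $Z$ but has an endpoint $w\in Z$. Then $N(V)\cap Z$ consists of $w$ and some edges at $w$.

(b) Let $D$ be a block and $v$ a vertex of $D\cap N(V)$ such that no face at $v$ lies in both. Then there is a vertex $w$, equal or adjacent to $v$ in $D$, such that $V$ is apart from every horizontal wall crossing $D$ with label outside $\operatorname{Near}(D,w)$. If $v$ is on a rung, one can take $w=v$.

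(c) Let $e\ne e'$ and $v=gF$. Let $U$ and $U'$ be horizontal walls crossing $D=gX_e$ and $D'=gX_{e'}$, with labels outside $\operatorname{Near}(D,v)$ and $\operatorname{Near}(D',v)$ respectively. Then $U$ and $U'$ are apart.

*Proof.* All the intersections below are connected, by Lemma 5.1.

(a) Every face of $N(V)$ at $w$ contains $x$, so none lies in $Z$. Let $y$ be an edge of $N(V)\cap Z$ at $w$. Its other endpoint is not on a rung, so it lies on exactly one further edge $y'$ of $N(V)$. The edges $y,y'$ form a corner of a face containing $x$. By fullness, $y'\not\subset Z$. This proves (a).

(b) We first find $w$ such that $I=N(V)\cap D$ consists of $w$ and edges at $w$.

If $v$ is on a rung, that rung is not in $D$, since otherwise a braid face of $D$ at $v$ would lie in $N(V)$. Apply (a) with $w=v$.

Otherwise $v$ lies on a single face $f$ of $N(V)$. By fullness, $D$ contains no two consecutive edges of $f$. If $D$ contains no edge of $f$ at $v$, then $I=\{v\}$. Suppose it contains such an edge $vw$. If $w$ is not on a rung, then $I$ is this edge. If $w$ is on a rung, that rung is the next edge of $f$, so it is not in $D$, and (a) applies.

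Now let $U$ cross $D$ with label outside $\operatorname{Near}(D,w)$. No vertex of $I$ is on a member of $U$, so $N(U)$ coincides with $D$ near $I$. By connectedness, $N(V)\cap N(U)=I$, which contains no face.

(c) If $e\cap e'=\emptyset$, the links of $D$ and $D'$ at $v$ are disjoint, so $D\cap D'=\{v\}$. If $e\cap e'=\{s\}$, their links at each vertex $gs^jF$ share only the corner of $f(g,s,s)$, so $D\cap D'$ is this power face.

For $e=\{s,t\}$, the power faces of $D$ at these vertices have labels in $g\{s,t,sts\}g^{-1}\subset\operatorname{Near}(D,v)$. The same holds for $D'$. So near $D\cap D'$ the two carriers coincide with $D$ and $D'$. Hence $N(U)\cap N(U')=D\cap D'$, which contains no braid face. ∎

## 6. A finite-index subgroup

From now on $G=G(6,2)$. In this section walls are those of $X(6,2)$.

**Lemma 6.1.** The stabilizer $H_U$ of a wall $U$ is quasiconvex in $G$.

*Proof.* Let $C(U)$ be the set of elements through which $U$ passes. By (W1), $C(U)$ is a finite union of cosets $H_Ug$. So it suffices to show that $C(U)$ is quasiconvex. The argument is a simple case of the quasiconvexity criterion in [GM].

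Use the word metric $d$ for the generators $S\cup\{\Delta_e\}$, and let triangles be $\delta$-slim. Given two elements of $C(U)$, join their vertices by a geodesic $z_0,\dots,z_n$ in the 1-skeleton of $N(U)$. Let $Q_i$ be the set of elements of $T(U,z_i)$, and let $Q=\bigcup Q_i\subset C(U)$. There are constants $\kappa,M$, independent of the two elements, with the following properties.

- Each $Q_i$ is $\kappa$-quasiconvex. This follows from (W2) and the quasiconvexity of $F$.
- $d(Q_i,Q_{i+1})\le1$, by (W3).
- $|i-j|\le M\,d(Q_i,Q_j)+M$. This follows from Lemma 5.1, since $g\mapsto gF$ is Lipschitz.

On a geodesic between the two elements, let $x$ be a point at maximal distance $r$ from $Q$. Let $y,z$ be the points of the geodesic at distance $2r$ from $x$ on either side, or the endpoints if these are closer. Choose nearest points $y'\in Q_i$ and $z'\in Q_j$ of $Q$. Then $d(y',z')\le6r$, so $|i-j|\le6Mr+M$.

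Join $y$ to $z$ by $[y,y']$, then at most $2|i-j|+1$ geodesics in the $(\kappa+1)$-neighbourhood of $Q$, then $[z',z]$. This path stays at distance at least $r-\kappa-1$ from $x$. Slimness of polygons gives
$$r-\kappa-1\le\delta\lceil\log_2(12Mr+2M+3)\rceil ,$$
which bounds $r$. ∎

**Lemma 6.2.** There is a finite-index normal subgroup $G'$ of $G$ with the following properties.

(a) Distinct walls in the same $G'$-orbit are apart.

(b) If $U,U'$ are apart and pass through a common element, then $U$ and $gU'$ are apart for all $g\in G'$.

*Proof.* Let $\mathcal B(U,U')$ be the set of $g\in G$ such that $U$ and $gU'$ are not apart. It is contained in $C(U)C(U')^{-1}$, so it is a finite union of double cosets $H_UgH_{U'}$. These are profinitely closed, by Lemma 6.1 and (Q4).

Thus $\mathcal B(U,U)\setminus H_U$ is a closed set not containing 1. So is $\mathcal B(U,U')$ when $U,U'$ are apart. Choose $G'$ to avoid these sets for the finitely many walls passing through 1. The general case follows by translation and normality. ∎

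## 7. Proof of Theorem B

Let $A'$ be the preimage of $G'$ in $A$. Bars denote images in $G$ or in $X(6,2)$.

Let $R$ be the right-angled Artin group with one generator $u_U$ for each $G'$-orbit of walls $U$ of $X(6,2)$. Two distinct generators are *adjacent*, and so commute, when their orbits contain walls that are not apart. There are finitely many generators, by (W1). Lemma 6.2(b) gives:

$$\text{If $U,U'$ are apart and pass through a common element, then $u_U,u_{U'}$ are distinct and non-adjacent.}\tag{5}$$

### The homomorphism

Present $A$ with generators $S\cup\{d_e\}$ and relations $d_e=\langle s,t\rangle_{m_e}$, for both orderings of each $e=\{s,t\}$. Let $\mathcal C$ be the Cayley 2-complex. Say that the 2-cell based at $g$ for the ordering $(s,t)$ *lies over* the braid face $f(\bar g,s,t)$.

For each wall $U$ of $X(6,2)$, define an integral 1-cochain $\eta_U$ on $\mathcal C$.

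- If $U$ is vertical, then $\eta_U(g,s)=1$ when $[\bar g,s]$ is a rung with positive head, and $\eta_U(g,s)=-1$ when it is a rung with positive tail.
- If $U$ is horizontal, then $\eta_U(g,s)=1$ when $f(\bar g,s,s)\in U$, and $\eta_U(g,d_e)=1$ when $U$ crosses $\bar gX_e$.

All other values are zero.

If $\eta_U$ is nonzero on an edge of a 2-cell, then that cell lies over a face of $N(U)$. Moreover, $\eta_U$ sums to zero around every such cell. In the vertical case the two rungs cancel. In the horizontal case the unique edge with the label of $U$ cancels the $d_e$-edge.

Assign to each edge $\epsilon$ of $\mathcal C$ the finite product
$$\lambda(\epsilon)=\prod_U u_U^{\eta_U(\epsilon)}\in R .$$
All the generators that occur on the boundary of a given 2-cell commute, and their exponents sum to zero. So $\lambda$ is well defined and extends multiplicatively to homotopy classes of edge paths. It is $A'$-invariant. We obtain a homomorphism
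$$\phi:A'\to R,\qquad \phi(a)=\lambda(\text{any path from $1$ to $a$}).$$
We show that $\phi$ is injective.

**Lemma 7.1.** Let $u_1,\dots,u_n$, with $n\ge1$, be generators of a right-angled Artin group, with consecutive ones distinct and non-adjacent. Let $j_i\neq0$, and let $w_i$ be a word in generators adjacent to $u_i$. Then $\prod_{i=1}^n u_i^{j_i}w_i\ne1$.

*Proof.* A trivial word reduces to the empty word by commutations and free cancellations. This pairs each letter with an inverse letter, in such a way that interleaved pairs involve adjacent generators.

Call the letters of the powers $u_i^{j_i}$ distinguished. Among the pairs containing a distinguished letter, take one that encloses the shortest subword, and say its distinguished letter is in factor $i$. The partner of this letter is not in factor $i-1$, $i$ or $i+1$. So the pair encloses a distinguished letter of factor $i-1$ or $i+1$. The pair of that letter cannot interleave with ours, so it lies inside ours. This contradicts minimality. ∎

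Call a path $\gamma$ a *$U$-segment* if $\lambda(\gamma)=u_U^jw$, where $j\ne0$ and $w$ is a word in generators adjacent to $u_U$. By Lemma 6.2(a), it suffices that $\eta_U(\gamma)\neq0$ and that every edge of $\gamma$ lies on a 2-cell over a face of $N(U)$. We use two kinds of segments.

*Horizontal segments.* A path from $g$ reading $d_e^j$, with $j\neq0$, is a $U$-segment for every horizontal wall $U$ crossing $\bar gX_e$.

*Vertical segments.* Let $V$ be a vertical wall of $X(\infty,\infty)$, and let $\bar V$ be the wall containing its image. Each face of $N(V)$ maps onto a face of $N(\bar V)$, and its two rungs map to the two rungs of that face, preserving positive ends.

Suppose $V$ passes through $g$ and $g'$, with $gF$ on the positive side and $g'F$ on the negative side. By (W2) and (W3), we can join $g$ to $g'$ by a path $\gamma$ in the 2-cells belonging to faces of $N(V)$. Then $\eta_{\bar V}(\gamma)=-1$, so $\gamma$ is a $\bar V$-segment.

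### Decomposing an element

Let $1\ne a\in A'$. Take a geodesic from $F$ to $aF$ in the 1-skeleton of $X(\infty,\infty)$. We cut it at vertices $F=v_0,v_1,\dots,v_k=aF$, with $k\geq 0$, as follows.

Let $V_i$ be the vertical wall of the port consisting of $v_{i-1}$ and the next edge of the geodesic. Let $v_i$ be the end of the maximal subpath that starts at $v_{i-1}$ and lies in $N(V_i)$.

This subpath crosses no second rung. If it did, and that rung were at distance $n$ from the first in the tree $V_i$, the subpath would use at least $2n+2$ edges to join two vertices at distance $2n$ along the positive side. So $v_{i-1}$ is on the positive side of $V_i$, and $v_i$ is on the negative side.

In the tree $T_{v_i}$ consider the subtrees
$$J_i=T(V_i,v_i),\qquad J_i'=T(V_{i+1},v_i),$$
with the conventions $J_0=\{1\}$ and $J_k'=\{a\}$. Choose elements $g_i\in J_i$ and $g_i'\in J_i'$ at minimal distance.

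Join $g_i$ to $g_i'$ by the syllables $d_e^j$ of the normal form of $g_i^{-1}g_i'$. By minimality, the coset of each syllable lies outside $J_i\cup J_i'$. Join $g'_{i-1}$ to $g_i$ by a $\bar V_i$-segment.

This writes a path from $1$ to $a$ as a nonempty concatenation of syllables and vertical segments. It remains to choose a horizontal wall for each syllable so that consecutive walls are apart.

### Choosing the walls

We first observe that the relevant local data survive in $X(6,2)$. Suppose $V$ passes through $g$. The link of $N(V)$ at $gF$ is either a single corner $[g,s]^+[g,t]^-$, or the set of all braid corners at one vertex $[g,s]^\pm$. The link of $N(\bar V)$ at $\bar gF$ has the same description, with the same letters.

By Lemma 2.1, these letters alone determine whether the link contains a given vertex $[g,u]^\pm$, and whether it contains a corner with coset $g\langle d_e\rangle$. So the answers are the same in both complexes.

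Suppose that the $\bar V_i$-segment and the $\bar V_{i+1}$-segment are consecutive, so that $g_i=g_i'$. The rung of $V_{i+1}$ at $v_i$ is represented by some $[g_i,u]^\pm$. By the choice of $v_i$, it is not in $N(V_i)$. So its image is not in $N(\bar V_i)$. By Lemma 5.2(a), $\bar V_i$ and $\bar V_{i+1}$ are apart.

Now consider a syllable at $v_i$, and let $D$ be its block in $X(6,2)$. If the syllable immediately follows the $\bar V_i$-segment, its coset contains $g_i$ and is not in $J_i$. Hence $D$ and $N(\bar V_i)$ share no face at $\bar v_i$. In this case let $w$ be the vertex given by Lemma 5.2(b). Otherwise put $w=\bar v_i$.

The block $D$ is crossed by at least six horizontal walls. By (4), we can assign to the syllable one whose label is outside
$$\operatorname{Near}(D,\bar v_i)\cup\operatorname{Near}(D,w).$$
This wall is apart from the walls of its neighbouring segments:

- It is apart from a preceding vertical wall, by the choice of $w$.
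- It is apart from the wall of a neighbouring syllable, by Lemma 5.2(c).
- It is apart from a following vertical wall $\bar V_{i+1}$, by Lemma 5.2(b). Here the coset of the syllable contains $g_i'$ and is not in $J_i'$, and $\bar v_i$ lies on a rung of $\bar V_{i+1}$.

Consecutive walls are therefore apart, and both pass through the image of the point where their segments meet. By (5) and Lemma 7.1, $\phi(a)\ne1$. Hence $A'$ embeds in $R$. ∎

## References

[BH] M. Bridson, A. Haefliger, *Metric spaces of non-positive curvature*, Springer, 1999.

[BJP] R. Blasco-García, A. Juhász, L. Paris, *Note on residual finiteness of Artin groups*, arXiv:1709.08538.

[BMP] R. Blasco-García, C. Martínez-Pérez, L. Paris, *Poly-freeness of even Artin groups of FC type*, Groups Geom. Dyn. 13 (2019).

[C+] V. Chepoi, F. Dragan, B. Estellon, M. Habib, Y. Vaxès, *Diameters, centers, and approximating trees of δ-hyperbolic geodesic spaces and graphs*, Proc. SoCG 2008.

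[CW] A. Cohen, D. Wales, *Linearity of Artin groups of finite type*, Israel J. Math. 131 (2002).

[D] F. Digne, *On the linearity of Artin braid groups*, J. Algebra 268 (2003).

[DJ] M. Davis, T. Januszkiewicz, *Right-angled Artin groups are commensurable with right-angled Coxeter groups*, J. Pure Appl. Algebra 153 (2000).

[GM] D. Groves, J. Manning, *Hyperbolic groups acting improperly*, Geom. Topol. 27 (2023).

[Go] K. Goldman, *2-dimensional Shephard groups*, arXiv:2411.15434.

[GV] A. Goldsborough, N. Vaskou, *Random Artin groups*, arXiv preprint, 2023.

[Hae] T. Haettel, *Cubulation of some triangle-free Artin groups*, arXiv:2003.09031.

[Hag] M. Hagen, *Weak hyperbolicity of cube complexes and quasi-arboreal groups*, J. Topol. 7 (2014).

[HJP] J. Huang, K. Jankiewicz, P. Przytycki, *Cocompactly cubulated 2-dimensional Artin groups*, Comment. Math. Helv. 91 (2016).

[HW] F. Haglund, D. Wise, *Special cube complexes*, Geom. Funct. Anal. 17 (2008).

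[J1] K. Jankiewicz, *Residual finiteness of certain 2-dimensional Artin groups*, Adv. Math. 405 (2022).

[J2] K. Jankiewicz, *Splittings of triangle Artin groups*, Groups Geom. Dyn. 18 (2024).

[J3] K. Jankiewicz, *Finite stature in Artin groups*, arXiv:2307.15209.

[JS] K. Jankiewicz, K. Schreve, *Profinite properties of algebraically clean graphs of free groups*, J. Pure Appl. Algebra 229 (2025).

[L] Y. Liu, *Virtual cubulation of nonpositively curved graph manifolds*, J. Topol. 6 (2013).

[M1] A. Martin, *Non-positively curved complexes of groups and boundaries*, Geom. Topol. 18 (2014).

[M2] A. Martin, *Combination of classifying spaces for proper actions*, arXiv:1310.0636.

[Mi] A. Minasyan, *Separable subsets of GFERF negatively curved groups*, J. Algebra 304 (2006).

[MS] G. Mangioni, A. Sisto, *Short hierarchically hyperbolic groups II: quotients and the Hopf property for Artin groups*, arXiv:2412.04364.

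[PW] P. Przytycki, D. Wise, *Graph manifolds with boundary are virtually special*, J. Topol. 7 (2014).
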